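# Linear systems of operators are undecidable modulo every integer

Claude

*Autonomous unpublished manuscript*

**Abstract.** Slofstra proved that it is undecidable whether a linear system over $\mathbb Z_2$ has an operator solution. The problem has remained open for odd moduli. For all $m,d\ge2$ we give a reduction from systems over $\mathbb Z_m$ to systems over $\mathbb Z_d$ that preserves finite-dimensional, approximate and arbitrary operator solvability. Hence all three problems are undecidable for every modulus. We also extend Slofstra's embedding theorem to every modulus. Finally, we obtain a dichotomy for operator constraint satisfaction with commutation constraints over any finite domain: the problem is in P if the language has bounded width, and is undecidable otherwise.

## 1. Introduction

Let $L$ be a finite list of equations $\sum_v a_vv=b$ over $\mathbb Z_d=\mathbb Z/d\mathbb Z$. Its *solution group* $\Gamma_d(L)$ has a central generator $J$ and a generator $x_v$ for each variable, with $J^d=x_v^d=1$. For each equation, the generators of the variables occurring in it commute, and $\prod_vx_v^{a_v}=J^b$.

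A *solution of $L$ in a nonzero von Neumann algebra $M$* is a homomorphism $\Gamma_d(L)\to U(M)$ sending $J$ to $\zeta_d=e^{2\pi i/d}$. We distinguish three kinds of solution:

- *finite-dimensional*: $M$ is a matrix algebra;
- *approximate*: $M$ is a tracial ultraproduct of matrix algebras;
- *operator*: $M$ is arbitrary.

Solutions of the first and last kinds correspond to perfect finite-dimensional and perfect commuting-operator strategies for the associated nonlocal game [CM, CLS, QW].

### Previous results

For $d=2$, Slofstra proved that the existence of each kind of solution is undecidable [S19, S20]. He also showed that some system has an approximate solution but no finite-dimensional one [S19], and that every finitely presented group embeds in a solution group [S20]. Undecidability passes to even $d$ through the inclusion $\mathbb Z_2\subseteq\mathbb Z_d$.

For odd $d$, the known results separate operator solutions from classical ones. Slofstra and Zhang [SZ] found classically unsolvable systems with operator solutions. Van Dobben de Bruyn and Roberson announced finite-dimensional examples for $d=3,5$ (see [Ci, DDZ]). Finite-dimensional examples for all $d$ were found independently in September 2026 by Ciardo [Ci], by Frembs [Fr], and by van Dobben de Bruyn, van Dobben de Bruyn and Zeman [DDZ]. Ciardo ends his paper by noting that the complexity of quantum linear equations modulo $n$ "remains open in the general case".

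For general constraint languages, the Boolean case is classified in [AKS, PS]. Culf and Mastel [CuM] proved undecidability for NP-hard languages when commutation constraints are available. Bulatov and Živný [BŽ] showed that operators give no advantage for languages of bounded width, and that all other languages simulate linear equations modulo some prime. Culf [Cu] asks whether entangled constraint satisfaction has a dichotomy theorem.

### New results

Call a nonempty system *standard* if every equation has at most three variables and is solvable on its own, and every variable occurs in an equation. This loses no generality. An equation with no scalar solution has no operator solution. A long equation can be split, without changing the solution group, by adding variables for its partial sums and for the pairwise sums of its variables.

Let $X=(X_v)$ be unitary matrices of a common size. For an equation $e$, put
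$$\operatorname{err}_e(X)=\sum_r\|r(X)-1\|_2^2 .$$
Here $r$ runs over the relators $x_v^d$, $[x_v,x_w]$ and $J^{-b}\prod x_v^{a_v}$ belonging to $e$, we substitute $\zeta_d$ for $J$, and $\|\cdot\|_2$ is the normalized Hilbert–Schmidt norm. The *defect* $\delta(L)$ is the infimum, over all $X$ of all sizes, of the average of $\operatorname{err}_e(X)$ over $e$. Thus $\delta(L)=0$ exactly when $L$ has an approximate solution.

**Theorem 1 (change of modulus).** Let $m,d\ge2$. There are constants $C,D$ and a polynomial-time algorithm that turns a standard system $L$ over $\mathbb Z_m$ into a standard system $L'$ over $\mathbb Z_d$, with at most $C$ times as many equations, such that:

1. if $L$ has a solution in $M$, then $L'$ has a solution in $M\otimes M_D(\mathbb C)$;
2. if $L'$ has a solution in $M$, then $L$ has a solution in $FMF$ for some nonzero projection $F\in M$;
3. $C^{-1}\delta(L)\le\delta(L')\le C\,\delta(L)$.

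Together with Slofstra's theorems for $m=2$, this gives the following at once.

**Corollary 2.** Fix any $d\ge2$. For each of the three kinds of solution, it is undecidable whether a linear system over $\mathbb Z_d$ has a solution of that kind. Each problem is polynomial-time equivalent to its counterpart over $\mathbb Z_2$. Moreover, some system over $\mathbb Z_d$ has an approximate solution but no finite-dimensional solution.

The equations of $L'$ have the forms $x+y=z$, $x=y$, $x=0$ and $x=1$. After adding a variable for $0$ and one for each $-x$, they can be written in the language $\{x+y+z=b,\ x=0\}$ of [Ci]. So Corollary 2 settles the problem stated there.

**Theorem 3 (embedding).** Let $d\ge2$, let $G$ be a finitely presented group, and let $z\in G$ be central of order $d$.

1. There are a finite system $L$ over $\mathbb Z_d$ and an embedding $G\hookrightarrow\Gamma_d(L)$ with $z\mapsto J$.
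2. Suppose that $G=\langle z,g_1,\dots,g_s\rangle$ with all $g_j^d=1$. The embedding can be chosen to send every $g_j$ to a generator $x_v$ if and only if, for each $1\le a<d$, the assignment $z\mapsto z^a$, $g_j\mapsto g_j^a$ extends to an endomorphism of $G$.

Applying part 1 to $H\times\mathbb Z_d$ shows that every finitely presented group $H$ embeds in a solution group over $\mathbb Z_d$.

For a finite relational structure $\mathbf A$, let $\mathbf A^+$ be $\mathbf A$ with the full binary relation added. Classically this relation imposes no condition. For operators it says that two variables commute.

**Theorem 4 (dichotomy).** If $\mathbf A$ has bounded width, then finite-dimensional, approximate and operator satisfiability of $\mathbf A^+$-instances all coincide with classical satisfiability and are in P. Otherwise all three are undecidable, and some instance has an approximate solution but no finite-dimensional solution.

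The bounded-width half is due to [BŽ]. The new case is that of languages which simulate linear equations only modulo odd primes. I do not prove the dichotomy for languages in which commutation cannot be expressed.

### The method

The method has a parallel in the work of Jezernik and Moravec [JM] on extensions in which commuting pairs have commuting lifts. In a central extension of this kind, the commuting pairs force commutator relations to lift, and the relations that can still fail are measured by a multiplier.

A solution group is also defined by commuting pairs. We take the universal group in which the matrices $1+(t-1)P$, for idempotents $P$ and $t^d=1$, lift compatibly with their commuting products. A single family of commuting pairs then forces the Steinberg commutator relation. The remaining multiplier is $K_2$, and we choose rings for which it vanishes.

Linear systems that express additivity on projections also appear in [Ci, Fr]. The map $P\mapsto1+(t-1)P$ appears in Dietzel's presentation of paraunitary groups [Di].

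## 2. Commuting pairs force the Steinberg relations

Rings are associative and unital, $[x,y]=xyx^{-1}y^{-1}$, and $E_{ij}$ are matrix units. The group $\mathrm{EL}_n(R)$ is generated by the matrices $1+aE_{ij}$ with $i\ne j$. For $n\ge3$, the Steinberg group $\mathrm{St}_n(R)$ has generators $x_{ij}(a)$, for $i\neq j$ and $a\in R$, and relations
$$x_{ij}(a)x_{ij}(b)=x_{ij}(a+b),$$
$$[x_{ij}(a),x_{jl}(b)]=x_{il}(ab)\quad(i\ne l),\qquad [x_{ij}(a),x_{kl}(b)]=1\quad(j\ne k,\ i\ne l).$$

Fix $d\ge 2$. Let $\Lambda_n(R)$ be the group with a generator $\langle P\rangle$ for each idempotent $P\in M_n(R)$ and relations
$$\langle P\rangle^d=1,\qquad \langle P\rangle\langle Q\rangle=\langle P+Q\rangle\quad\text{whenever }PQ=QP=0 .$$

Orthogonal idempotents give commuting generators. So do any commuting idempotents $P,Q$, since they are sums of the orthogonal idempotents $PQ$, $P(1-Q)$ and $(1-P)Q$. In particular $J:=\langle I\rangle$ is central. Hence $\Lambda_n(R)$ is the solution group of the system
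$$L_n(R):\qquad \langle P\rangle+\langle Q\rangle=\langle P+Q\rangle\quad(PQ=QP=0),\qquad \langle I\rangle=1$$
over $\mathbb Z_d$. This system is finite when $R$ is finite.

Each $g\in \mathrm{GL}_n(R)$ induces an automorphism $\alpha_g\colon\langle P\rangle\mapsto\langle gPg^{-1}\rangle$. Put $h_i=\langle E_{ii}\rangle$.

Assume that $d$ is invertible in $R$, and let
$$B=R[t]/(1+t+\dots+t^{d-1}),$$
with $t$ central. Then $t^d=1$ in $B$. Also $t-1$ is invertible, since $1+t+\dots+t^{d-1}\equiv d$ modulo $t-1$. There is a homomorphism
$$\varepsilon\colon\Lambda_n(R)\to \mathrm{GL}_n(B),\qquad \langle P\rangle\mapsto1+(t-1)P .$$

**Proposition 5.** Let $n\ge3$ and let $d$ be invertible in $R$. There is a homomorphism $\sigma\colon \mathrm{St}_n(B)\to\Lambda_n(R)$, natural in $R$ and compatible with increasing $n$, with the following properties. Write $N$ for its image.

1. $\varepsilon\sigma(x_{ij}(f))=1+fE_{ij}$.
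2. Every $h_l$ normalizes $N$, and $h_i\,\sigma(x_{ij}(f))\,h_i^{-1}=\sigma(x_{ij}(tf))$.
3. $\alpha_g(h_i)\in Nh_i$ for all $g\in \mathrm{EL}_n(R)$ and all $i$.
4. If $d\mid n$, then $J\in N$.

*Proof.* For $i\ne j$ and $a\in R$, define
$$u_{ij}(a)=\langle E_{ii}+aE_{ij}\rangle\,h_i^{-1}.$$
This element commutes with $h_ih_j$, and with $h_l$ for $l\ne i,j$. Let $U_{ij}$ be the subgroup generated by all $h_i^ru_{ij}(a)h_i^{-r}$. Under conjugation, $h_j$ acts on $U_{ij}$ as $h_i^{-1}$ does, and $h_l$ acts trivially for $l\ne i,j$.

*Step 1: rows and columns.* The idempotents $E_{jj}-aE_{ij}$ and $E_{ii}+aE_{ij}$ are orthogonal, with sum $E_{ii}+E_{jj}$. Therefore $\langle E_{jj}-aE_{ij}\rangle=h_ju_{ij}(a)^{-1}$. More generally,
$$\Big\langle E_{ii}+\sum_{j\ne i}a_jE_{ij}\Big\rangle=\Big(\prod_{j\ne i}u_{ij}(a_j)\Big)h_i,\qquad 
\Big\langle E_{jj}-\sum_{i\ne j}a_iE_{ij}\Big\rangle=h_j\Big(\prod_{i\ne j}u_{ij}(a_i)\Big)^{-1},\tag{1}$$
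with the products taken in any order.

To prove the first formula, let $P$ be the idempotent on its left. Then $P$ and the idempotents $E_{jj}-a_jE_{ij}$, $j\ne i$, are pairwise orthogonal with sum $I$. So
$$\prod_{j\ne i}\big(h_ju_{ij}(a_j)^{-1}\big)\cdot\langle P\rangle=h_1\cdots h_n$$
for any order of the factors. Move the $h_j$ to the left and cancel them. The second formula follows in the same way, using the idempotents $E_{ii}+a_iE_{ij}$, $i\neq j$.

Since the order in (1) is arbitrary, $u_{ij}(a)$ commutes with $u_{il}(b)$ and with $u_{lj}(b)$ for distinct $i,j,l$. Conjugating by powers of the $h$'s gives
$$[U_{ij},U_{il}]=[U_{ij},U_{lj}]=1.\tag{2}$$
By orthogonality, also $[U_{ij},U_{kl}]=1$ when $\{i,j\}\cap\{k,l\}=\varnothing$.

*Step 2: additivity.* Take distinct $i,j,l$ and put $g=1-E_{lj}$. Then
$$g(E_{ii}+aE_{ij}+bE_{il})g^{-1}=E_{ii}+(a+b)E_{ij}+bE_{il}.$$
So $\alpha_g$ fixes $h_i$, and (1) gives
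$$\alpha_g\big(u_{ij}(a)u_{il}(b)\big)=u_{ij}(a+b)u_{il}(b).$$
The cases $b=0$ and $a=0$ show that the left side also equals $u_{ij}(a)\cdot u_{ij}(b)u_{il}(b)$. Hence
$$u_{ij}(a+b)=u_{ij}(a)u_{ij}(b).\tag{3}$$

*Step 3: the commuting pair.* For distinct $i,j,l$, the idempotents
$$P=E_{ii}+aE_{ij}+abE_{il},\qquad Q=E_{ii}+E_{jj}+bE_{jl}$$
satisfy $PQ=QP=P$. Put $x=u_{ij}(a)$, $y=u_{jl}(b)$, $w=u_{il}(ab)$ and $w'=h_iwh_i^{-1}$. Then $\langle P\rangle=xwh_i$ and $\langle Q\rangle=yh_jh_i$. By (2), both $w$ and $w'$ commute with $x$ and $y$. We obtain
$$\langle P\rangle\langle Q\rangle=xyw\,h_i^2h_j,\qquad \langle Q\rangle\langle P\rangle=yxw'\,h_i^2h_j .$$
These two elements are equal, so
$$[u_{ij}(a),u_{jl}(b)]=h_iu_{il}(ab)h_i^{-1}\,u_{il}(ab)^{-1}.\tag{4}$$

*Step 4: construction of $\sigma$.* By (2), the left side of (4) centralizes $U_{il}$. Taking $b=1$, we see that every conjugate $h_i^ru_{il}(a)h_i^{-r}$ equals $u_{il}(a)$ modulo the centre of $U_{il}$. The elements $u_{il}(a)$ commute with each other by (3). So $U_{il}$ is abelian.

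The relations $(u_{ij}(a)h_i)^d=h_i^d=1$ give $\prod_{r=0}^{d-1}h_i^ru_{ij}(a)h_i^{-r}=1$. Hence $u_{ij}$ extends to a surjective homomorphism $(B,+)\to U_{ij}$ by
$$u_{ij}\Big(\sum_ra_rt^r\Big)=\prod_rh_i^ru_{ij}(a_r)h_i^{-r}.$$
Conjugating (4) by $h_i^rh_l^{-r'}$ gives
$$[u_{ij}(at^r),u_{jl}(bt^{r'})]=u_{il}\big((t-1)ab\,t^{r+r'}\big).$$
These commutators centralize $U_{ij}$ and $U_{jl}$. So the commutator map is multiplicative in each argument, and
$$[u_{ij}(f),u_{jl}(f')]=u_{il}\big((t-1)ff'\big)\qquad(f,f'\in B).$$
Thus $\sigma(x_{ij}(f)):=u_{ij}\big((t-1)^{-1}f\big)$ respects all the Steinberg relations. Naturality and part 2 are immediate from the definition. Part 1 follows from $\varepsilon(u_{ij}(at^r))=1+(t-1)at^rE_{ij}$.

*Step 5: parts 3 and 4.* For part 3 it suffices to show, for $g=1+cE_{jl}$, that $\alpha_g(h_i)\in Nh_i$ for all $i$ and that $\alpha_g(N)\subseteq N$. The first claim holds because
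$$\alpha_g(h_j)=u_{jl}(-c)h_j,\qquad \alpha_g(h_l)=h_lu_{jl}(-c)^{-1},$$
and the other $h_i$ are fixed.

For the second claim, fix $i\notin\{j,l\}$. By the Steinberg relations, $N$ is generated by the groups $U_{ik}$ and $U_{ki}$ with $k\neq i$. Conjugation by $g$ preserves the set of matrices $E_{ii}+\sum_{k\ne i}a_kE_{ik}$ and the set of matrices $E_{ii}-\sum_{k\ne i}a_kE_{ki}$. Since $\alpha_g$ fixes $h_i$, formula (1) shows that $\alpha_g$ maps $U_{ik}$ and $U_{ki}$ into $N$. This proves part 3.

All the $E_{ii}$ are conjugate under $\mathrm{EL}_n(R)$, so $h_i\in Nh_1$. Therefore $J=h_1\cdots h_n\in Nh_1^n$, which proves part 4. ∎

## 3. Proof of Theorem 1

### The gadget

Fix $n=3d$ and a finite field $k$ with $|k|\equiv1\pmod{md}$. Choose $\lambda,\omega\in k^\times$ of orders $m$ and $d$. For a nonempty finite set $S$, let $k^S$ be the ring of functions $S\to k$. An idempotent of $M_n(k^S)$ is a function $P$ from $S$ to the idempotents of $M_n(k)$.

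We use Steinberg's theorem that $\mathrm{St}_n(k)\to \mathrm{SL}_n(k)$ is an isomorphism for a finite field $k$ and $n\ge5$ [St, §6]; see also [Mi, §9].

Moreover $\mathrm{St}_n(R\times R')=\mathrm{St}_n(R)\times \mathrm{St}_n(R')$. The only commutation not given by a defining relation is that of $x_{ij}(a,0)$ with $x_{ji}(0,b)$, and it follows from $x_{ji}(0,b)=[x_{jl}(0,b),x_{li}(0,1)]$. Hence $\mathrm{St}_n(k^S)=\mathrm{SL}_n(k)^S$.

Proposition 5 and the inclusion $R\subseteq B$ now give homomorphisms
$$\sigma_S\colon \mathrm{SL}_n(k)^S\to\Lambda_n(k^S).$$
Put $\Delta=\operatorname{diag}(\lambda,\lambda^{-1},1,\dots,1)$ and define a homomorphism
$$\theta_S\colon\mathbb Z_m^S\to\Lambda_n(k^S),\qquad \theta_S(f)=\sigma_S\big((\Delta^{f(s)})_{s\in S}\big).$$
A map $p\colon S\to S'$ induces a homomorphism $p^*\colon\Lambda_n(k^{S'})\to\Lambda_n(k^S)$, given by $\langle P\rangle\mapsto\langle P\circ p\rangle$. By naturality,
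$$p^*\theta_{S'}(f)=\theta_S(f\circ p).\tag{5}$$
We write $*$ for a one-point set.

**Lemma 6.**

1. $\Lambda_n(k)$ has a finite-dimensional unitary representation $\rho$ with $\rho(J)=\zeta_d$.
2. If $\pi$ is any nonzero unitary representation of $\Lambda_n(k)$ with $\pi(J)=\zeta_d$, then $\zeta_m$ is an eigenvalue of $Z=\pi(\theta_*(1))$.

*Proof.* (1) The map $\langle P\rangle\mapsto1+(\omega-1)P$ is a homomorphism to the finite group $\mathrm{GL}_n(k)$. It sends $J$ to the central element $\omega I$ of order $d$. Take the $\zeta_d$-eigenspace of this element in the regular representation.

(2) If $\pi\sigma_*$ were trivial, then $\pi(N)=1$ by Proposition 5(2), and so $\pi(J)=1$ by Proposition 5(4). Thus $\pi\sigma_*$ is nontrivial on $\mathrm{SL}_n(k)$. It is therefore nontrivial on the subgroup $\{1+aE_{13}\}\cong(k,+)$, whose conjugates generate $\mathrm{SL}_n(k)$.

Choose a unit vector $\xi$ on which this subgroup acts by a nontrivial character $\chi$. Conjugation by $\Delta$ multiplies $a$ by $\lambda$, and the $m$ characters $a\mapsto\chi(\lambda^ra)$ are distinct. So $\xi,Z\xi,\dots,Z^{m-1}\xi$ are orthonormal. Since $Z^m=1$, the vector $\sum_r\zeta_m^{-r}Z^r\xi$ is the required eigenvector. ∎

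Let $D$ be the dimension of $\rho$.

### The reduction

Let $L$ be a standard system over $\mathbb Z_m$. Put $S_*=*$ and $S_v=\mathbb Z_m$ for each variable $v$. For each equation $e$, let $S_e$ be the set of assignments to its variables that satisfy it. Let $p_{e,*}\colon S_e\to S_*$ be the constant map, and for $v$ occurring in $e$ let $p_{e,v}(s)=s(v)$.

The variables of $L'$ are symbols $\langle P\rangle_c$, where $c$ is $*$, a variable or an equation, and $P$ is an idempotent of $M_n(k^{S_c})$. For each equation $e$ of $L$, let $L'_e$ consist of:

- the system $L_n(k^{S_c})$ in the variables $\langle P\rangle_c$, for $c=e$, for $c=*$, and for each variable $c$ of $e$;
- the equations $\langle P\rangle_c=\langle P\circ p_{e,c}\rangle_e$, for $c=*$ and for each variable $c$ of $e$.

Let $L'$ be the concatenation of the lists $L'_e$. Up to renaming variables, there are only finitely many possibilities for $L'_e$. This gives the bounds on size and running time.

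**Part 1.** Let $(X_v)$ solve $L$ in $M$. Let $(\Pi^v_s)_{s\in S_v}$ be the spectral projections of $X_v$. Let $(\Pi^e_s)_{s\in S_e}$ be the joint spectral projections of the variables of $e$, and put $\Pi^*_*=1$. Assign
$$\langle P\rangle_c\ \longmapsto\ \sum_{s\in S_c}\Pi^c_s\otimes\rho\big(\langle P(s)\rangle\big).\tag{6}$$
For each $c$, this is a representation of $\Lambda_n(k^{S_c})$ with $J\mapsto\zeta_d$. The remaining equations hold because $\Pi^c_{s'}$ is the sum of the $\Pi^e_s$ with $p_{e,c}(s)=s'$.

**Part 2.** Let $Z$ be a fixed word for $\theta_*(1)$ in the variables $\langle P\rangle_*$. Let $Y_v$ be a fixed word for $\theta_{\mathbb Z_m}(\mathrm{id})$ in the variables $\langle P\rangle_v$.

Consider an equation $e\colon\sum a_vv=b$. By (5), in $\Gamma_d(L'_e)$ we have $Z=\theta_{S_e}(1)$ and $Y_v=\theta_{S_e}(p_{e,v})$. In $\mathbb Z_m^{S_e}$ we have $\sum a_vp_{e,v}=b\cdot 1$. Since $\theta_{S_e}$ is a homomorphism, the relations
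$$Z^m=Y_v^m=[Y_v,Z]=[Y_v,Y_w]=1,\qquad\prod_vY_v^{a_v}=Z^b\tag{7}$$
hold in $\Gamma_d(L'_e)$ for all variables $v,w$ of $e$.

Now evaluate these words in a solution of $L'$ in $M$. Let $F\in M$ be the $\zeta_m$-eigenprojection of $Z$. It is nonzero by Lemma 6(2), and it commutes with every $Y_v$. By (7), the unitaries $Y_vF$ solve $L$ in $FMF$.

**Part 3.** All implied constants depend only on $m$ and $d$. To *round* a unitary $X$ means to move each eigenvalue to a nearest $m$th root of unity. This changes $X$ by $O(\|X^m-1\|_2)$.

*Upper bound.* Let $X$ be a family of unitary matrices for $L$, and put $\gamma_e=\operatorname{err}_e(X)^{1/2}$. Round each $X_v$ to $\tilde X_v$. We claim that each single equation $e$ has an exact solution $(X^e_v)$, in the same matrix algebra, with $\|X^e_v-\tilde X_v\|_2=O(\gamma_e)$.

Treat the at most three variables of $e$ in turn. Average $\tilde X_v$ under conjugation by the finite abelian group generated by the unitaries already chosen. Take a unitary polar part of the average inside the commutant of that group, and round it. Each operation moves the matrix by $O(\gamma_e)$. This produces commuting unitaries of order dividing $m$. The joint eigenspaces on which $e$ fails have total normalized trace $O(\gamma_e^2)$. On them, replace the eigenvalues by a fixed scalar solution of $e$. This proves the claim.

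Now use (6), taking $\Pi^v$ from $\tilde X_v$ and $\Pi^e$ from $(X^e_v)$. All equations of $L'_e$ hold exactly, except the equations $\langle P\rangle_v=\langle P\circ p_{e,v}\rangle_e$. Their two sides differ by $O(\gamma_e)$, because the spectral projections are fixed polynomials in the unitaries. Averaging over $e$ gives $\delta(L')=O(\delta(L))$.

*Lower bound.* Take a family of unitary matrices for $L'$. Let $\eta_e$ be the sum of the errors of the equations in $L'_e$. Let $\eta$ be the average and $\eta_0$ the minimum of the $\eta_e$. It suffices to prove $\delta(L)=O(\eta)$.

Each relator in (7) is a product of boundedly many conjugates of relators of $\Gamma_d(L'_e)$ and their inverses. So (7) holds up to $O(\eta_e^{1/2})$. Round $Z$, and let $F$ be the $\zeta_m$-eigenprojection of the result.

There is a constant $\kappa>0$ such that $\eta_0<\kappa$ implies $\operatorname{tr}F\ge\kappa$, where $\operatorname{tr}$ is the normalized trace. Otherwise a tracial ultraproduct of counterexamples would be an exact representation of $\Lambda_n(k)$ with $J=\zeta_d$ and $F=0$, contrary to Lemma 6(2).

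Since $\delta(L)$ is bounded by a constant, we may assume $\eta<\kappa$. Then $\operatorname{tr}F\ge\kappa$. For every equation $e$ containing $v$,
$$\|FY_v-Y_vF\|_2=O(\eta_e^{1/2}),\qquad \|ZF-\zeta_mF\|_2=O(\eta_e^{1/2}).$$
Let $W_v$ be a unitary polar part of $T=FY_vF$ on the range of $F$. Since $T$ is a contraction,
$$\|W_v-T\|_2\le\|F-T^*T\|_2\le\|(1-F)Y_vF\|_2=O(\eta_e^{1/2}).$$
Substituting in (7) and renormalizing the trace gives $\operatorname{err}_e(W)=O(\eta_e/\kappa)$. Averaging over $e$ completes the proof. ∎

## 4. Proof of Theorem 3

Let $k$ be a finite field with an element $\omega$ of multiplicative order $d$. Let $V$ be a $k$-vector space of countably infinite dimension, and put $R=\operatorname{End}_k(V)$. Evaluation at $t=\omega,\dots,\omega^{d-1}$ identifies $B$ with $R^{d-1}$.

We use the standard fact that $K_1(R)=K_2(R)=0$, which holds because $R$ is an infinite sum ring (the Eilenberg swindle [Wa, We]). Hence $K_1(B)=K_2(B)=0$. This says that the map of stable groups $\mathrm{St}(B)\to \mathrm{GL}(B)$ is an isomorphism.

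Write $\Lambda_n=\Lambda_n(R)$, and let $\Lambda_\infty$ be the direct limit of these groups under $P\mapsto P\oplus0$.

**Lemma 7.** The map $\varepsilon\colon\Lambda_\infty\to \mathrm{GL}(B)$ is an isomorphism.

*Proof.* Since $\varepsilon\sigma$ is an isomorphism, it suffices to show that $\sigma$ is onto. Let $P\in M_r(R)$ be idempotent. As endomorphisms of $V^{r+2}$, both $P+E_{r+1,r+1}$ and $E_{r+1,r+1}$ have image and kernel of countably infinite dimension. So they are conjugate by some $g\in \mathrm{GL}_{r+2}(R)$. By Whitehead's lemma, $g\oplus g^{-1}\in \mathrm{EL}_{2r+4}(R)$. Proposition 5(3) now gives $\langle P\rangle h_{r+1}\in Nh_{r+1}$. Thus $\langle P\rangle\in N$. ∎

**Part 1.** For $1\le a<d$, induce the $k$-valued character $z\mapsto\omega^a$ of $\langle z\rangle$ to $G$, and take a direct sum of countably many copies. This gives $\rho_a\colon G\to R^\times$ with $\rho_a(z)=\omega^a$, and $\rho_1$ is faithful. So $\rho=(\rho_a)_a\colon G\to B^\times$ is injective, and $\rho(z)=t$.

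By Lemma 7, the map $g\mapsto\operatorname{diag}(\rho(g),1,1,\dots)$ defines a homomorphism $G\to\Lambda_\infty$ with $z\mapsto h_1$. Since $G$ is finitely presented, for some $r$ it lifts to
$$\varphi\colon G\to\Lambda_r,\qquad \varphi(z)=h_1,\qquad \varepsilon\varphi(g)=\operatorname{diag}(\rho(g),1,\dots,1).$$
It remains to replace $h_1$ by $J$. We do this by multiplying together commuting copies of $\varphi$.

Write $[r]=\{1,\dots,r\}$. An injection $\iota\colon[r]\to[n]$ induces a homomorphism $\Lambda_r\to\Lambda_n$ by relabelling matrix entries. Let $\varphi_\iota$ be its composite with $\varphi$.

Consider the finitely many injections $\iota\colon[r]\to[r+1]$ with $\iota(1)=1$. By Lemma 7, the corresponding maps $\varphi_\iota$ agree in $\Lambda_\infty$. Since $G$ is finitely generated, they already agree in $\Lambda_n$ for some $n\ge2r$. Fix this $n$.

Applying permutations of $[n]$, we get $\varphi_\iota=\varphi_{\iota'}$ for all injections $\iota,\iota'\colon[r]\to[n]$ with $\iota(1)=\iota'(1)$ and $|\operatorname{im}\iota\cup\operatorname{im}\iota'|\le r+1$. Any two injections with the same value at $1$ are joined by a chain of such pairs. So $\varphi_\iota$ depends only on $i=\iota(1)$, and we call it $\varphi_i$.

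For $i\ne j$, we can represent $\varphi_i$ and $\varphi_j$ by injections with disjoint images. Hence $\varphi_i(G)$ and $\varphi_j(G)$ commute, and
$$\Phi(g)=\varphi_1(g)\cdots\varphi_n(g)$$
defines a homomorphism $G\to\Lambda_n$. It satisfies $\Phi(z)=h_1\cdots h_n=J$. It is injective because $\varepsilon\Phi(g)=\rho(g)I$.

Finally, $\Lambda_n$ is the direct limit of the solution groups of the finite subsystems of $L_n(R)$. Since $G$ is finitely presented, $\Phi$ factors through one of these groups by a map sending $z$ to $J$. This map is injective because $\Phi$ is.

**Part 2.** In every solution group, $x_v\mapsto x_v^a$, $J\mapsto J^a$ defines an endomorphism. It preserves the subgroup generated by $J$ and any set of generators $x_v$. This proves necessity.

Conversely, let $\psi_a$ be the given endomorphisms. Repeat the proof of part 1 with $\rho_a=\rho_1\psi_a$. For each $j$, write $\rho_1(g_j)=\sum_{b=0}^{d-1}\omega^bP_{j,b}$ with orthogonal idempotents $P_{j,b}\in R$ summing to $1$. Then $\rho(g_j)=\sum_bt^bP_{j,b}$.

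By Lemma 7, we may choose $r$ so large that $\varphi(g_j)=\prod_b\langle P_{j,b}E_{11}\rangle^b$. It follows that $\Phi(g_j)=\prod_b\langle P_{j,b}I\rangle^b$. Choose the finite subsystem so large that these identities hold in its solution group and that, for each $j$, the factors commute there. Now add new variables $y_j$ and equations $y_j=\sum_bb\,\langle P_{j,b}I\rangle$. The solution group is unchanged, and $g_j$ maps to $x_{y_j}$. ∎

## 5. Proof of Theorem 4

Let $\mathbf A$ have finite domain $A$ and finitely many relations. A *solution in $M$* of an instance assigns to each variable $y$ orthogonal projections $(\Pi^y_b)_{b\in A}$ in $M$ with sum $1$. For each constraint $T(y_1,\dots,y_r)$, the projections of $y_1,\dots,y_r$ must commute, and $\prod_i\Pi^{y_i}_{b_i}=0$ whenever $(b_1,\dots,b_r)\notin T$. The three kinds of solution are defined as before.

**Bounded width.** In this case classical satisfiability is in P. Bulatov and Živný [BŽ] proved that an instance satisfiable by operators on any Hilbert space is classically satisfiable. Their formulation uses the unitaries $\sum_b\zeta_{|A|}^b\Pi^y_b$, after identifying $A$ with $\mathbb Z_{|A|}$. Apply their theorem after deleting the constraints that use the full relation.

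**Unbounded width.** A *polymorphism of arity $S$* is a homomorphism $f\colon\mathbf A^S\to\mathbf A$. For $p\colon S\to S'$, put $f^p(a)=f(a\circ p)$.

We use the characterization of bounded width by Barto and Kozik [BK], in the form given by [BOP]; see also the last section of [Ci]. If $\mathbf A$ does not have bounded width, then there are $d\ge2$ and a map $\xi$ with the following property. To each polymorphism $f$ of nonempty finite arity $S$, it assigns a vector $\xi(f)\in\mathbb Z_d^S$ such that
$$\sum_{s\in S}\xi(f)_s=1,\qquad \xi(f^p)_{s'}=\sum_{p(s)=s'}\xi(f)_s .\tag{8}$$

Let $L$ be a standard system over $\mathbb Z_d$, with sets $S_v,S_e$ and maps $p_{e,v}$ as in Section 3. We build an $\mathbf A^+$-instance by the usual polymorphism construction.

- For each variable or equation $c$ of $L$, introduce variables $y_{c,a}$ for $a\in A^{S_c}$.
- Impose the constraints saying that $a\mapsto y_{c,a}$ is a polymorphism.
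- Impose the full relation on every pair $y_{c,a},y_{c,a'}$.
- Identify $y_{v,a}$ with $y_{e,\,a\circ p_{e,v}}$ whenever $v$ occurs in $e$.

We claim that this instance has a solution in $M$ if and only if $L$ does.

Given a solution of $L$ with spectral projections $\Pi^c_s$, assign to $y_{c,a}$ the projections $\sum_{s:\,a(s)=b}\Pi^c_s$ for $b\in A$. This respects the identifications. It satisfies the constraints because each map $a\mapsto a(s)$ is a polymorphism.

Conversely, take a solution of the instance. For each $c$, the projections of the variables $y_{c,a}$ commute. Their joint spectral projections $F^c_f$ are indexed by the polymorphisms $f$ of arity $S_c$. By the identifications, $F^v_g$ is the sum of those $F^e_f$ with $f^{p_{e,v}}=g$. Define
$$X_v=\sum_g\zeta_d^{\,\sum_{j\in\mathbb Z_d}\xi(g)_j\,j}\,F^v_g .$$
By (8), for every equation $e$ containing $v$,
$$X_v=\sum_f\zeta_d^{\,\sum_{s\in S_e}\xi(f)_s\,s(v)}\,F^e_f .$$
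So the unitaries $X_v$ occurring in $e$ commute. For each $f$, the assignment $\sum_s\xi(f)_s\,s$ is an affine combination of solutions of $e$, and therefore solves $e$. Hence $(X_v)$ solves $L$ in $M$.

This proves the claim, and Theorem 4 follows from Corollary 2. ∎
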